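\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.25in]{geometry}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bK}{\mathbb K}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\fc}{\mathfrak c}
\newcommand{\ff}{\mathfrak f}
\newcommand{\bE}{\mathbf E}
\newcommand{\Loc}{\operatorname{Loc}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\msh}{\mu\mathrm{sh}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\sHom}{\mathcal{H}\mathit{om}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Cone}{\operatorname{Cone}}
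\newcommand{\gr}{\operatorname{gr}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Rigidity and Maslov classes of exact Lagrangians in plumbings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a plumbing, along a tree, of cotangent bundles of closed manifolds of dimension at least $3$. Assuming a depth condition on the loop space homology of the cores, we prove that every closed exact Lagrangian in $M$ has vanishing Maslov class, is isomorphic in the Fukaya category to a surgery of distinct cores, and is homotopy equivalent to that surgery. The condition holds if the fundamental group is not virtually free, for every product of three manifolds, and for connected sums of these with anything. It cannot be omitted: if one of two cores is a product of two spheres, the plumbing contains a closed exact Lagrangian with non-zero Maslov class.
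\end{abstract}
\maketitle

\section{Introduction}

\subsection{Context}

A closed exact Lagrangian in a cotangent bundle is isomorphic to the zero-section in the Fukaya category, and is homotopy equivalent to it. This was first established for Lagrangians of Maslov class zero \cite{FSS,Nadler,Abouzaid}. Kragh and Abouzaid \cite{Kragh} then showed that the Maslov class always vanishes, and Guillermou \cite{Guillermou} reproved all of this with sheaves. For plumbings of cotangent bundles of manifolds of dimension $n\geq 3$, the general results are generation theorems for graded Lagrangians:
\begin{itemize}
\item Abouzaid and Smith \cite[Theorem 1.1]{AS} proved that, in a plumbing with two cores, a closed exact Lagrangian brane of Maslov class zero is a twisted complex of cores carrying local systems. They noted that the argument extends to trees.
\item Karabas and Lee \cite{KL} computed the wrapped Fukaya category for any plumbing graph. Jeong, Karabas and Lee \cite{JKL} used this to extend the generation theorem to immersed graded Lagrangians and, with further generators, to graphs with cycles.
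\end{itemize}
These theorems leave two questions. Is the hypothesis on the Maslov class automatic, as it is in a cotangent bundle? And which twisted complexes come from embedded Lagrangians? The second is answered in \cite{AS} when the cores are homology spheres with suitable fundamental groups. Here we answer both for a large class of cores, and show that the first has a negative answer in general, even for two simply connected cores.

\medskip
\noindent\textbf{\emph{Convention.}} Throughout, $n\geq3$. Cores and Lagrangians are connected, but are not assumed to be orientable or spin. We write $\Loc(Y)$ for the $\infty$-category of local systems of unbounded complexes on a space $Y$, of any rank. A local system is \emph{ordinary} if its stalks lie in degree $0$.

\subsection{Results}

Let $Q$ be a closed connected $n$-manifold and $Q^\circ$ the complement of an open ball. For a field $k$, the inclusion induces a map of cocommutative graded Hopf algebras
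\[
R=H_*(\Omega Q^\circ;k)\longrightarrow A=H_*(\Omega Q;k).
\]
Adapting the terminology of \cite{FHLT}, we say that a Hopf algebra $B$ has \emph{depth at least $d$} if $\Ext^i_B(k,F)=0$ for all $i<d$ and all free graded $B$-modules $F$.

\begin{defin}\label{def:thick}
The manifold $Q$ is \emph{deep over $k$} if $R\to A$ is onto, and $A$ is a free module over some Hopf subalgebra $B\subset R$ of depth at least $2$. A closed manifold is \emph{thick} if, for each prime field $k$, it has a connected summand (possibly itself) which is deep over $k$.
\end{defin}

\begin{prop}\label{prop:examples}
Each of the following conditions implies that $Q$ is thick, and hence that its connected sum with any closed $n$-manifold is thick:
\begin{enumerate}
\item $\pi_1(Q)$ is not virtually free;
\item $Q$ is a product of three closed manifolds of positive dimension;
\item $H_*(\Omega Q;k)$ has depth at least $3$ for every prime field $k$.
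\end{enumerate}
\end{prop}

Finite groups count as virtually free. The third case includes the simply connected compact Lie groups of rank at least $3$.

Let $M$ be a plumbing of cotangent bundles of closed $n$-manifolds $Q_v$, indexed by the vertices of a finite tree. Its core is $\fc=\bigcup Q_v$. It has a stable polarisation $\rho$ restricting to $TQ_v$ on each $Q_v$, which we use to define gradings and signs. For a non-empty subtree $S$, put $\fc_S=\bigcup_{v\in S}Q_v$; collapsing the other cores gives a retraction $M\to\fc_S$. A \emph{smoothing} of $\fc_S$ is obtained by performing one of the two Lagrange surgeries at each of its double points. It is an exact Lagrangian, diffeomorphic to a connected sum of the $Q_v$ with $v\in S$.

\begin{thm}\label{thm:main}
Suppose that every $Q_v$ is thick, and let $L\subset M$ be any closed exact Lagrangian.
\begin{enumerate}
\item The Maslov class of $L$ vanishes, and $w_i(L)=w_i(\rho)|_L$ for $i=1,2$. Hence $L$ defines an object of the $\bZ$-graded Fukaya category over $\bZ$.
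\item This object is quasi-isomorphic to a smoothing $N$ of some $\fc_S$, with a suitable grading and rank one local system. It is a twisted complex in which each core occurs at most once, with a local system of rank one.
\item The map $L\to M\to\fc_S$ lifts, up to homotopy, to a homotopy equivalence $L\to N$.
\end{enumerate}
\end{thm}

For two thick cores, the Maslov and spin hypotheses of \cite[Theorem 1.1]{AS} are therefore superfluous. Moreover, up to shifts and rank one local systems, exactly four twisted complexes occur: $Q_0$, $Q_1$ and their two surgeries.

\begin{cor}\label{cor:fillings}
Let $Q$ be thick, and let $K\subset D^*Q$ be an exact Lagrangian filling of the boundary of a cotangent fibre. Either $K$ is contractible, or the projection $K/\partial K\to Q$ is a homotopy equivalence.
\end{cor}

In \cite[Section 2.2]{AS}, fillings of Maslov class zero are shown to be homology balls when $Q$ is a homology sphere whose fundamental group is non-trivial and has no non-trivial finite-dimensional representation. Such a group is not virtually free, so Corollary \ref{cor:fillings} contains that result.

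Dehn twists show that part (2) of Theorem \ref{thm:main} fails for spheres. One might still hope that part (1) holds for all cores, so that the theorem of Abouzaid and Smith would apply to every exact Lagrangian. This is false.

\begin{thm}\label{thm:counter}
Let $Q_0=S^a\times S^b$, where $a,b\geq1$ and $a+b=n\geq3$, and let $Q_1$ be any closed $n$-manifold. The plumbing $M$ of $T^*Q_0$ and $T^*Q_1$ contains a closed exact Lagrangian whose Maslov class is not the restriction of a class in $H^1(M;\bQ)$. In particular, its Maslov class is non-zero for every grading of $M$.
\end{thm}

The loop space homology of $S^a\times S^b$ has depth $2$, and its fundamental group is trivial or $\bZ$. Thus the number three cannot be lowered in either of the last two cases of Proposition \ref{prop:examples}, and ``not virtually free'' cannot be weakened to ``infinite''. We do not claim that thickness is necessary for the conclusions of Theorem \ref{thm:main}, and we do not classify Lagrangians when it fails.

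\begin{rem}
As in the work on cotangent bundles \cite{FSS,FSS2,Abouzaid,Guillermou}, we attach to $L$ a local system $E$ of fibrewise Floer complexes, twist by local systems from the base, and compare the ring $H^*(L)$ with the matrix algebra $\End(E)$. In a plumbing, $E$ is defined only on a punctured core, and only its compactly supported endomorphisms are certain to come from $L$. Thickness provides enough of these to detect whether $\End(E)$ is commutative. The last step in the proof of Theorem \ref{thm:counter} compares the two surgeries of Polterovich \cite{Polterovich}. Husin \cite{Husin} used that comparison to find non-zero Maslov classes after attaching a cylindrical handle to a Weinstein domain.
\end{rem}

\section{Examples and applications}

This section proves Proposition \ref{prop:examples} and Theorem \ref{thm:counter}, and deduces Corollary \ref{cor:fillings} from Theorem \ref{thm:main}. Here and later we use the fact that, over a cocommutative Hopf algebra, the tensor product of a free module with any module is free.

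\subsection{Thick manifolds}

\begin{proof}[Proof of Proposition \ref{prop:examples}]
We show that $Q$ is deep over each prime field $k$.

(1) The universal cover of $Q$ is non-compact, so it has the homotopy type of an $(n-1)$-complex. The inclusion of the preimage of $Q^\circ$ is $(n-1)$-connected, and therefore has a homotopy section. Hence $R\to A$ is onto. By accessibility \cite{Dunwoody85}, $\pi_1(Q)=\pi_1(Q^\circ)$ has a finitely generated subgroup with one end. Its group algebra $B$ has depth at least $2$, and $A$ is free over it.

(2) Write $Q=Q'\times Q''\times Q'''$. The inclusions of $Q'\times Q''$ and of $Q'''$ factor through $Q^\circ$. So $R\to A$ is onto, and $R$ contains $H_*(\Omega Q')\otimes H_*(\Omega Q'')$.

We claim that $H_*(\Omega Q')$ is free over a finitely generated, infinite-dimensional Hopf subalgebra $B'$. If $\pi_1(Q')$ is infinite, take its group algebra. Otherwise, let $C$ be the loop space homology of the universal cover. It is infinite-dimensional and of finite type, and it is free over each Hopf subalgebra \cite{MM}. If the claim failed, $C$ would be an increasing union of finite-dimensional Hopf algebras. It would be injective over each of them, with socles starting in degrees tending to infinity. This would give $\Ext^*_C(k,C)=0$, whereas \cite{FHLT} shows that $\Ext^*_C(k,C)\neq0$ for every simply connected finite complex.

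Choose $B''$ in the same way, put $B=B'\otimes B''$, and let $F$ be a free $B$-module. A free module over an infinite-dimensional Hopf algebra has no invariants \cite{Sweedler}. Hence $\Ext^0_B(k,F)=0$, and $\Ext^1_B(k,F)$ embeds in the $B''$-invariants of $\Ext^1_{B'}(k,F)$. Since $B'$ is finitely generated, $\Ext^1_{B'}(k,-)$ commutes with direct sums. So $\Ext^1_{B'}(k,F)$ is free over $B''$ and has no invariants.

(3) It suffices to construct a Hopf algebra section of $R\to A$. For a bimodule $X$ we have $HH^i(A,X)=\Ext^i_A(k,X^{\rm ad})$, and the adjoint action on a free bimodule is free. Thus $HH^1$ and $HH^2$ vanish on free bimodules.

Let $D=C_*(\Omega Q^\circ)$, graded homologically. Attaching the top cell gives $C_*(\Omega Q)\simeq D\langle t\rangle$, where $dt=\omega$ is a cycle of degree $n-2$. On the other hand, $D\simeq D\langle t,w\rangle$ with $dt=\omega-w$. Filter the latter algebra by the number of occurrences of $w$. The filtration is finite in each degree, since $|w|=n-2>0$, and gives a multiplicative spectral sequence
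\[
A\langle w\rangle=\bigoplus_{m\geq0}A(wA)^m\ \Longrightarrow\ R
\]
in which $w$ is a permanent cycle. The first non-zero differential would restrict to a derivation from $A$ into a free bimodule. This derivation would be the commutator with an element of degree $-1$, and hence zero. So $\gr R=A\langle w\rangle$. In particular $R\to A$ is onto, and $\gr^mR$ is a free bimodule for $m\geq1$.

The vanishing of $HH^2$ lets us lift the identity of $A$, one step of the filtration at a time, to a graded algebra map $s\colon A\to R$. The maps $\Delta s$ and $(s\otimes s)\Delta$ agree in $A\otimes A$. If they first differed in filtration $m\geq1$, their difference would be a derivation of degree $0$ into $\bigoplus_{i+j=m}\gr^iR\otimes\gr^jR$. By cocommutativity, the adjoint action on each summand is the tensor product of the adjoint actions, so it is free. The derivation is therefore inner. Its target lies in positive degrees, so it is zero. Thus $s$ is a map of Hopf algebras.
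\end{proof}

If $G$ is a simply connected compact Lie group of rank $r$, then $H_*(\Omega G;k)$ is a finitely generated commutative Hopf algebra of Krull dimension $r$ \cite{Bott}. By Borel's structure theorem it contains a regular sequence of length $r$, so its depth is at least $r$.

\subsection{Fillings of the Legendrian unknot}

\begin{lem}\label{lem:whitehead}
Let $g$ be a map of closed connected $n$-manifolds which is an isomorphism on $\pi_1$, respects $w_1$, and has degree $\pm1$ with twisted coefficients. If $g$ is an isomorphism on cohomology in degrees at most $n-2$, with all ordinary local coefficients, then $g$ is a homotopy equivalence.
\end{lem}

\begin{proof}
The groups $H^{n-1}$ and $H^n$ are Poincar\'e dual to $H_1$ and $H_0$, on which $g$ is an isomorphism. Apply Whitehead's theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fillings}]
Plumb $Q_0=Q$ with the torus $Q_1=T^n$ along the given fibre, and replace the disc $Q_1\cap D^*Q$ by $K$. This gives a closed exact Lagrangian $L=\bar K\# Q_1$, where $\bar K=K/\partial K$. The map from $L$ to $\fc=Q\vee Q_1$ is the pinch map to $\bar K\vee Q_1$, followed by the wedge of the projection and the identity. It has degree one on $Q_1$, so the subtree $S$ of Theorem \ref{thm:main} contains the vertex $1$.

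If $S=\{1\}$, collapsing $K$ is a homotopy equivalence $L\to Q_1$, so $K$ is simply connected and acyclic. Otherwise, $L\to Q\vee Q_1$ is $(n-1)$-connected and has degree $\pm1$ on $Q$, because the same holds for $N$. The pinch map is also $(n-1)$-connected. Hence $\bar K\vee Q_1\to Q\vee Q_1$ is $(n-1)$-connected, and so is its retract $\bar K\to Q$. Now apply Lemma \ref{lem:whitehead}.
\end{proof}

\subsection{A Lagrangian with non-zero Maslov class}\label{sec:counter}

Let $\gamma\subset\bC\setminus\{0\}$ be an embedded curve in the closed first or fourth quadrant, which coincides with the two sides of that quadrant outside a small disc. The \emph{neck} $\gamma\cdot S^{n-1}\subset\bC^n$ is an exact Lagrangian which agrees with $\bR^n\cup i\bR^n$ outside a small ball. The two quadrants give the two surgeries \cite{Polterovich}. The squared phase of the neck is the argument of $(\gamma'\gamma^{n-1})^2$. Along a path from $\bR^n$ to $i\bR^n$ it changes by
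\begin{equation}\label{eq:phase}
(n-2)\pi\ \text{ for the first quadrant},\qquad -(n-2)\pi\ \text{ for the fourth}.
\end{equation}

\begin{lem}\label{lem:triple}
Let $Q_0=S^a\times S^b$. There is an exact Lagrangian immersion of a closed connected manifold $Z$ in $T^*Q_0$, of odd degree over $Q_0$, which is an embedding apart from one triple point. Near that point the sheets are the graphs of $df_0,df_1,df_2$, where the $f_j$ are the values of a single primitive on $Z$, and:
\begin{enumerate}
\item $f_0-f_2$ and $f_1-f_2$ have non-degenerate maxima;
\item $f_0-f_1$ has a non-degenerate critical point, with critical value $0$.
\end{enumerate}
\end{lem}

\begin{proof}
Define $u\colon S^a\to[0,1]$ by $u=\sin(d/2)$, where $d$ is the distance from the north pole. The complement of the south pole is an open unit ball on which $u$ is the radius. At the south pole, $u$ is smooth with a non-degenerate maximum. Define $v\colon S^b\to[0,1]$ in the same way.

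Put $\zeta=e^{2\pi i/3}$, and consider the kite in $\bC$ with vertices $0,\ 1,\ 2e^{i\pi/3},\ \zeta$. It has right angles at $1$ and $\zeta$. Its preimage in the first quadrant under $z\mapsto z^{4/3}$, reflected in both axes, is a disc with four smooth sides and four convex corners. Choose a diffeomorphism from $[-1,1]^2$ to this disc which commutes with both reflections and is the identity near $0$. Composing with $z^{4/3}$ gives a map $F$ from $[0,1]^2$ onto the kite. Over $\{uv\neq0\}\subset Q_0$, consider the three smooth functions
\[
f_j=\Re\big(\zeta^{-j}F(u,v)\big),\qquad j=0,1,2.
\]
We take the closure of the union of the graphs of the $df_j$.

Near $u=v=0$, the $f_j$ are the three values of $\Re w^4$, where $w^3=u+iv$. The closure is there parametrised by $(s,t)\in\bR^a\times\bR^b$, with base point and covector
\[
\big((|s|^2-3|t|^2)s,\ (3|s|^2-|t|^2)t\big),\qquad \tfrac43(s,-t).
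\]
This is a smooth embedding.

Near a point with $u=0$ and $v>0$, the formula $F(-u,v)=\zeta^2\overline{F(u,v)}$ extends $F$ as a local diffeomorphism. So $f_1$ is even in $u$, and $f_2(u,v)=f_0(-u,v)$. The function $f_1$ is therefore smooth on $Q_0$, and the $T^*S^a$ component of $df_1$ vanishes at $u=0$. The other two graphs join to form the set of points
\[
\big(u\xi,\ (\partial_uf_0)\,\xi\big)\times\big(y,\ d_yf_0\big),\qquad u\in(-\epsilon,\epsilon),\quad \xi\in S^{a-1},
\]
with $y$ in an open subset of $S^b$. At $u=0$ the vector $\partial_uF$ is non-zero and perpendicular to $\zeta$, so $\partial_uf_0\neq0$. Hence this piece is embedded and is disjoint from the graph of $df_1$. The case $v=0$ is symmetric. We have obtained an immersion of a closed connected manifold $Z$, whose generic fibre over $Q_0$ has three points. The $f_j$ fit together to give a primitive.

The remaining multiple points lie over critical points of
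\[
f_0-f_2=\sqrt3\,\Re(e^{-i\pi/6}F),\quad f_1-f_2=\sqrt3\,\Re(-iF),\quad f_0-f_1=\sqrt3\,\Re(e^{i\pi/6}F).
\]
There are none with $0<u,v<1$, since $dF$ is invertible there. On the side $u=1$, the derivative $\partial_vF$ is a positive multiple of $i$, so the $v$-derivatives of these three functions have signs $(+,+,-)$. On the side $v=1$, the derivative $\partial_uF$ is a positive multiple of $e^{i\pi/6}$, so their $u$-derivatives have signs $(+,+,+)$. Thus the only critical point is $u=v=1$, and the Hessians there are as stated. Finally, $F(1,1)=2e^{i\pi/3}$ gives $f_0=f_1$ at that point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
Take the plumbing point $q\in Q_0$ to lie under the triple point. After rescaling, $Z$ lies in a copy of $D^*Q_0\subset M$ which meets $Q_1$ in the fibre over $q$. Use local coordinates $x$ centred at $q$, and subtract $df_2$ from the fibre coordinate $y$. Then the sheet $df_2$ is $\bR^n$, and $Q_1$ is $i\bR^n$. By Lemma \ref{lem:triple}(1), the other two sheets satisfy $\langle x,y\rangle<0$ except at the origin.

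Join $\bR^n$ to $i\bR^n$ by a small neck in the first quadrant. This neck avoids the origin and satisfies $\langle x,y\rangle\geq0$, so it is disjoint from the other two sheets. We obtain an exact immersion of $Z\# Q_1$ with a single transverse double point. By Lemma \ref{lem:triple}(2), its primitive takes the same value on the two branches there.

Resolve the double point by a much smaller neck, in either of the two ways. This adds one generator to the first homology, and the period of the Liouville form on that generator tends to $0$ as the neck shrinks. Fix a bump function $\chi$ near $q$ which equals $1$ under both necks, and replace $f_0$ by $f_0+\delta\chi$. For small $\delta$ this creates no double points, and it changes the period by $\pm\delta$. So we can cancel the period, and we obtain closed exact embedded Lagrangians $L_+$ and $L_-$.

The new generators are represented by loops in $D^*Q_0$ which are homotopic to one another there. By \eqref{eq:phase}, their Maslov indices differ by $n-2\neq0$. Suppose that the Maslov classes of $L_\pm$ were the restrictions of classes $\nu_\pm\in H^1(M;\bQ)$. Then $\nu_+$ and $\nu_-$ would agree on $Z$. Since $Z\to Q_0$ has odd degree, it is onto on $H_1(-;\bQ)$, so they would agree on $D^*Q_0$. This is a contradiction, so one of $L_\pm$ has the required property.
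\end{proof}

\section{From Lagrangians to microsheaves on the core}

In this section the $Q_v$ are arbitrary, $L\subset M$ is a closed exact Lagrangian, and the coefficient ring $k$ is $\bZ$ or a field. Let $Q_v^\circ$ be the complement in $Q_v$ of small open balls around its plumbing points, and let $F_v$ be a cotangent fibre over $Q_v^\circ$. We embed twisted local systems on $L$ in microsheaves on $\fc$. Embeddings of this kind are due to Nadler and Shende \cite{NS}. We need one which respects tensor products and agrees with Floer theory, and we assemble it from \cite{GPS2,GPS3,Sylvan}.

\subsection{Embedding the plumbing in a cosphere bundle}

For each edge $vw$, glue thin neighbourhoods of $Q_v\times\{0\}\subset Q_v\times\bR$ and $Q_w\times\{0\}\subset Q_w\times\bR$ near the plumbing point by $(x,z)\mapsto(x,z-|x|^2)$. We get an $(n+1)$-manifold containing the $Q_v$ as co-oriented hypersurfaces, with one non-degenerate tangency for each edge. Call their union the \emph{front}. Let $Y$ be the double of a regular neighbourhood of the front. It is a closed manifold which retracts onto the front. The Legendrian lift of the front to $S^*Y$ is a copy of $\fc$.

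Near $Q_v$, identify $S^*Y$ with $J^1Q_v$ and consider the hypersurface $z=p(\xi)$. Here $\xi$ is a vector field equal to $\frac12x\,\partial_x$ near each plumbing point, and cut off radially. The gluing maps preserve the equation $z=\frac12p\cdot x$, on which the Liouville form is radial. So these pieces form a Liouville hypersurface $M_0\subset S^*Y$ with core $\fc$ and completion $M$. The stable polarisation $\rho$ is the pullback of $TY$.

Choose a neighbourhood $M_0\times[-\epsilon,\epsilon]$, with contact form $dt+\lambda$, whose projection lies in the interior of a small closed regular neighbourhood $Y_1$ of the front. After shrinking $L$ by the Liouville flow, we may lift it to a Legendrian $\Lambda\subset M_0\times(0,\epsilon)$. Then
\[
\ff=\fc\sqcup\Lambda
\]
is the core of a Liouville hypersurface $M_0\sqcup D^*L$. After a small perturbation, all of these data are real analytic.

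\subsection{General results}

Write $\Sh_\ff(Y)$ for the category of sheaves whose microsupport at infinity lies in $\ff$, and $\msh$ for the Kashiwara--Schapira sheaf of categories. Put
\[
\cC=\msh_\fc(\fc),\qquad \Loc^\tau(L)=\msh_\Lambda(\Lambda).
\]
Since $\Lambda$ is smooth, $\msh_\Lambda$ is locally constant with stalk $\Mod k$. So the objects of $\Loc^\tau(L)$ are twisted local systems, and tensoring with an object of rank one, if there is one, gives $\Loc(L)\simeq\Loc^\tau(L)$. There are microlocalisation functors
\[
\Loc^\tau(L)\xleftarrow{\ \mu_L\ }\Sh_\ff(Y)\xrightarrow{\ \mu_M\ }\cC .
\]
Pulling back along $Y\to\fc\simeq M$, each $U\in\Loc(M)$ acts on these three categories by $-\otimes U$ and by $\sHom(U,-)$. Neither operation enlarges microsupports, and both commute with $\mu_L$ and $\mu_M$. We omit pullbacks of local systems from the notation.

We use the following two results. A change in the sign of the Liouville form turns a plumbing into a plumbing of the same manifolds, so we suppress the opposite categories which appear in the first.
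\begin{itemize}
\item By \cite[Theorems 1.1 and 1.4, and diagram (1.4)]{GPS3}, there are equivalences
\[
\Sh_\ff(Y)\simeq\Mod\cW(T^*Y,\ff),\quad \cC\simeq\Mod\cW(M),\quad \Loc^\tau(L)\simeq\Mod\cW(T^*L).
\]
The grading and orientation data on $T^*L$ are restricted from $M$. Cotangent fibres and cocores corepresent stalks and microstalks. The left adjoints of $\mu_M$ and $\mu_L$ are induced by the functors $o_M$ and $o_L$ which multiply a Lagrangian by a small arc around the stop. The second equivalence is the one determined by $M_0\subset S^*Y$.
\item In the category $\cW(M\times\bC,\ff)$, the functor $o_L$ is a Morita equivalence, and $\cV=o_L^{-1}o_M\colon\cW(M)\to\Perf\cW(T^*L)$ is the Viterbo restriction functor \cite{GPS2}. Pullback of modules along $\cV$ is fully faithful \cite[Theorem 1.8]{Sylvan}. This is proved over fields; it follows over $\bZ$, since a complex of abelian groups is acyclic if its derived tensor product with each prime field is.
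\end{itemize}

\begin{prop}\label{prop:embedding}
There is a fully faithful functor $\Phi\colon\Loc^\tau(L)\to\cC$ such that:
\begin{enumerate}
\item $\Phi$ is a functor of $\Loc(M)$-module categories, and commutes with $\sHom(U,-)$ for $U\in\Loc(M)$;
\item $\Phi$ corresponds to pullback along $\cV$; in particular, the microstalk of $\Phi T$ along $Q_v$ is $\Hom(\cV F_v,T)$, where $\cV F_v$ is compact;
\item if $L$ is a brane, its Yoneda module is the image of an object of rank one.
\end{enumerate}
\end{prop}

\begin{proof}
The neighbourhood of $M_0$ is the boundary at infinity of a sector $M\times\bC_{\Re\geq0}$. This gives functors
\[
\cW(T^*Y,\ff)\longleftarrow\cW(M\times\bC_{\Re\geq0},\ff)\longrightarrow\cW(M\times\bC,\ff)
\]
compatible with $o_L$ and $o_M$. Let $Z_\lambda$ be the Liouville field. The contact vector field $-t\partial_t-Z_\lambda$ is negative for $t>0$, and carries $M_0\times(0,\epsilon]$ into itself. Cut off its Hamiltonian so that it vanishes along $\Lambda$. The resulting flow is a cofinal negative wrapping of each object $o_LX$, and is the same in all three categories. Hence both functors are quasi-isomorphisms on $\hom(-,o_LX)$. Moreover $\hom(T^*_yY,o_LX)=0$ for $y\notin Y_1$.

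Let $\mu_L^*$ be the left adjoint of $\mu_L$. We have shown that $\mu_L^*$ is fully faithful, and that $\Phi=\mu_M\mu_L^*$ is pullback along $\cV$. This gives (2) and the full faithfulness of $\Phi$. We have also shown that $\mu_L^*$ takes values in the subcategory $\cA$ of sheaves which vanish outside $Y_1$.

An object of $\cA$ killed by $\mu_L$ is locally constant off the front, so it vanishes off the front. Its microstalks along $\fc$ then vanish too, so it is zero. Thus $\mu_L|_\cA$ is conservative, and it is an equivalence with inverse $\mu_L^*$. Since $\cA$ is preserved by $-\otimes U$ and $\sHom(U,-)$, this proves (1).

For (3), work in $M\times\bC$, and thicken the stop $\fc$ to $M_0$, which does not change the category. Both $o_LL$ and $o_ML$ are isotopic to the product of $L$ with a line separating the two stops. Rotating the line until its ends approach the stops is a cofinal wrapping. It remains cofinal if $\Lambda$ is enlarged to a full copy of $M_0$, and the category then becomes $\cW(M)$. So $\hom(o_M-,o_LL)$ is, up to shift, the Yoneda module of $L$. The zero-section of $T^*L$ meets a fibre once, so it corresponds to an object of rank one.
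\end{proof}

\subsection{Microsheaves near a plumbing point}\label{sec:local}

Over $Q_v^\circ$, the sheaf $\msh_\fc$ is the sheaf of categories of local systems. Near the plumbing point of an edge $vw$, its sections are the representations in complexes of the free graded quiver
\begin{equation}\label{eq:quiver}
x\colon E_v\to E_w,\qquad y\colon E_w\to E_v,\qquad |x|+|y|=2-n.
\end{equation}
Here $E_v$ and $E_w$ are the microstalks. The restrictions to the two boundary spheres are the local systems on which the generator of $H_{n-2}(\Omega S^{n-1})$ acts by $\pm yx$ and $\pm xy$. See \cite[Section 6.2]{GPS3} and the computation of the plumbing sector in \cite{KL}. We record three consequences.
\begin{enumerate}
\item If $x$ and $y$ are null-homotopic at some edge, then the object is a direct sum of objects supported on the two sides of that edge, because the graph is a tree.
\item The local objects with $E_w=0$ are the local systems on a ball in $Q_v$.
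\item The local objects with $x$ invertible restrict by equivalences to local systems on either boundary sphere. The same holds for $y$.
\end{enumerate}

\section{Each core occurs at most once}

Theorem \ref{thm:main} follows from two propositions about a single vertex, proved in Sections \ref{sec:approx}--\ref{sec:higher}. In both, $k$ is a field and $Q_v$ has a connected summand which is deep over $k$. Nothing is assumed about the other cores. We let $\bK$ be either $k$ or, when $k=\bF_2$, the graded field $k[\beta^{\pm1}]$ with $|\beta|=1$.

\begin{prop}\label{prop:rank}
If $\cL$ is a $\bK$-linear object of rank one in $\Loc^\tau(L)$, then the microstalk of $\Phi\cL$ along $Q_v$ has rank at most one over $\bK$.
\end{prop}

\begin{prop}\label{prop:pure}
Suppose that $\Loc^\tau(L)$ has an object of rank one over $k$, and use it to identify $\Loc^\tau(L)$ with $\Loc(L)$. Let $T$ be an ordinary local system on $L$, of any rank. If the microstalk of $\Phi k$ along $Q_v$ vanishes, then so does that of $\Phi T$. Otherwise, the two microstalks are concentrated in the same degree.
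\end{prop}

We first deduce the three parts of the theorem.

\subsection{Vanishing of the Maslov class}

Take $k=\bF_2$ and $\bK=k[\beta^{\pm1}]$. The $k$-linear autoequivalences of $\Mod k$ form the discrete group of shifts. So the twisting of $\Loc^\tau(L)$ is pulled back from the circle, where its monodromy is a shift. Since $\bK\cong\bK[1]$, there is a $\bK$-linear object $\cL$ of rank one. Put $P=\Phi\cL$. By Proposition \ref{prop:embedding},
\[
\End_\bK^*(P)\cong H^*(L;k)\otimes\bK
\]
as algebras over $H^*(M;k)$. In particular, $P$ is indecomposable.

By Proposition \ref{prop:rank} and Section \ref{sec:local}(1), the support of $P$ is $\fc_S$ for a subtree $S$, its microstalks there have rank one, and at each edge of $S$ one of $x,y$ is invertible. Choose such an arrow at each edge, and consider the objects supported on $\fc_S$ for which the chosen arrows are invertible. By Section \ref{sec:local}(2) and (3), they form a $\Loc(M)$-module category equivalent to $\Loc(N)$, where $N$ is a connected sum of the $Q_v$ with $v\in S$. Signs play no role in characteristic $2$, and shifts can be absorbed because $S$ is a tree. As $P$ has rank one, we also have
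\[
\End_\bK^*(P)\cong H^*(N;k)\otimes\bK
\]
as algebras over $H^*(M;k)$.

The map $H^*(M;k)\to H^*(N;k)$ is onto. Hence $H^*(M;k)\to H^*(L;k)$ is onto with the same kernel. It follows that $H^*(L;k)\cong H^*(N;k)$ as graded algebras over the Steenrod algebra. By Wu's formula, the isomorphism preserves Stiefel--Whitney classes. For $i<n$ we have $w_i(N)=w_i(\rho)|_N$, so $w_i(L)=w_i(\rho)|_L$ for $i=1,2$. Looking at degree $n$, we see that $L\cdot F_v$ is odd for $v\in S$.

The map $L\to\fc_S$ is an isomorphism on mod $2$ cohomology in degrees at most $2$. Its mapping cone therefore has no mod $2$ homology, and hence no rational homology, in degrees at most $2$. So the map is an isomorphism on $H^1(-;\bQ)$, and the Maslov class $\mathfrak m$ of $L$ satisfies $m\,\mathfrak m=\nu|_L$ for some integer $m\geq1$ and some $\nu\in H^1(\fc_S;\bZ)$.

Take the $m$-th power of the quadratic volume form on $M$, and multiply it by a circle-valued function representing $-\nu$. With respect to this trivialisation, $L$ can be graded, and $HF^*(F_v,L;k)$ is graded by $\frac1m\bZ$. For $v\in S$ this group is finite-dimensional, and it is non-zero because $L\cdot F_v$ is odd. Moving $F_v$ around a loop $\gamma\subset Q_v^\circ$ identifies it with its shift by $\pm\nu(\gamma)/m$. Thus $\nu$ vanishes on each $Q_v$ with $v\in S$. Hence $\nu=0$ and $\mathfrak m=0$, which proves Theorem \ref{thm:main}(1).

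\subsection{The twisted complex}

Choose a brane structure on $L$ and work over $\bZ$. Let $P=\Phi\bZ$ be its Yoneda module. Each microstalk of $P$ is a perfect complex which, by Proposition \ref{prop:rank}, has rank at most one over every prime field. So it is either $0$ or a copy of $\bZ$ in some degree $d_v$. As before, the support of $P$ is $\fc_S$ for a subtree $S$.

At an edge of $S$, at most one of $x,y$ is non-zero, because $|x|+|y|\neq0$. One of them is non-zero modulo each prime, because the reduction of $P$ is indecomposable. So exactly one is an isomorphism and the other is zero. The difference $d_w-d_v$ determines which is which, and its two possible values differ by $n-2$. Since $S$ is a tree, an object of this form is determined by $S$ and these differences, up to a shift and tensor product with a rank one local system on $M$.

The same description applies to each smoothing $N$ of $\fc_S$. By \eqref{eq:phase}, switching the surgery at one edge changes $d_w-d_v$ by $\pm(n-2)$ at that edge, and leaves the other differences alone. So some smoothing has the same differences as $P$. After a shift and a twist by a rank one local system, its Yoneda module is $P$, and it is therefore quasi-isomorphic to $L$.

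Finally, orient $S$ by the invertible arrows. There are no cycles, so $P$ has a filtration whose quotients are rank one local systems on the $Q_v$, one for each $v\in S$. This proves Theorem \ref{thm:main}(2).

\subsection{The homotopy type}

Apply Proposition \ref{prop:embedding} to both $L$ and $N$. For every ordinary local system $U$ on $\fc_S$ we get
\begin{equation}\label{eq:cohomology}
H^*(L;U)\cong\Hom^*(P,P\otimes U)\cong H^*(N;U),
\end{equation}
compatibly with the maps from $H^*(\fc_S;U)$. Up to homotopy, $\fc_S$ is obtained from $N$ by attaching $n$-cells. So $H^i(\fc_S;U)\to H^i(L;U)$ is an isomorphism for $i\leq n-2$. The case $i=0$ shows that $\Pi=\pi_1(L)$ surjects onto $\pi=\pi_1(\fc_S)$. The case $i=1$, with $U=\Hom(\bZ[\pi],\bQ/\bZ)$, shows that the kernel $\Pi_0$ is perfect.

\begin{lem}
The group $\Pi_0$ is free, and hence trivial.
\end{lem}

\begin{proof}
Fix a prime field $k$, and normalise the microstalk functors so that those of $P$ lie in degree $0$. Let $\cH\subset\cC$ consist of the objects supported on $\fc_S$ with all microstalks in degree $0$. This subcategory is closed under extensions. At each edge of $S$, one arrow in \eqref{eq:quiver} now has degree $0$ and the other has degree $2-n<0$. So an object of $\cH$ consists of a $k[\pi_1Q_v]$-module for each $v\in S$, together with one linear map for each oriented edge. By Proposition \ref{prop:pure}, $\Phi$ restricts to an exact functor from $k[\Pi]$-modules to $\cH$, and
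\[
H^1(\Pi_0;T)=\Ext^1_\Pi(k[\pi],T)=\Ext^1_\cH(P\otimes k[\pi],\Phi T).
\]
The object $P\otimes k[\pi]$ has a free module at each vertex. An extension of it by $\Phi T$ therefore splits at each vertex, and is specified by linear maps from $k[\pi]$ to the microstalks of $\Phi T$, one for each edge. Such maps lift along surjections. So $H^1(\Pi_0;-)$ takes surjections of $k[\Pi]$-modules to surjections.

Embed $T$ in an injective $k[\Pi]$-module $J$. Then $H^2(\Pi_0;T)=H^1(\Pi_0;J/T)$ is a quotient of $H^1(\Pi_0;J)=0$. Every $k[\Pi_0]$-module is a summand of a restricted module, so $\Pi_0$ has cohomological dimension at most one over $k$. Taking $k=\bF_p$ for all $p$ shows that $\Pi_0$ is torsion-free. Taking $k=\bQ$, Dunwoody's theorem \cite{Dunwoody79} shows that it acts on a tree with finite stabilisers. Hence it is free.
\end{proof}

Since $L$ has dimension $n$, the only obstruction to lifting $L\to\fc_S$ to $N$ is the pullback of the primary obstruction class in $H^n(\fc_S;\pi_n(\fc_S,N))$. That class vanishes on $N$, so by \eqref{eq:cohomology} it vanishes on $L$. Let $g\colon L\to N$ be a lift. It is an isomorphism on $\pi_1$ and on cohomology in degrees at most $n-2$, and it respects $w_1$. The map $H^n(\fc_S;U)\to H^n(N;U)$ is onto, so $g^*$ agrees with \eqref{eq:cohomology} in degree $n$. Thus $g$ has degree $\pm1$, and Lemma \ref{lem:whitehead} proves Theorem \ref{thm:main}(3).

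\subsection{Local systems on a punctured manifold}\label{sec:approx}

It remains to prove Propositions \ref{prop:rank} and \ref{prop:pure}. Let $Q$ be deep over $k$, with $B\subset R\to A$ as in Definition \ref{def:thick}. Write $Q=Q^\circ\cup D$, where $D$ is a closed ball, and choose a base point $q\in\partial D$. Let $i\colon\partial D\to Q^\circ$ and $j\colon Q^\circ\to Q$ be the inclusions. A subscript $\sharp$ denotes the left adjoint of pullback of local systems.

For $E\in\Loc(Q^\circ)$, the cohomology $H(E)$ of the stalk $E_q$ is a graded $B$-module. Call a morphism $\eta$ in $\Loc(Q^\circ)$ \emph{resolving} if $H(\eta)=0$ and the fibre $W$ of $\eta$ has $H(W)$ free over $B$. A local system on $Q^\circ$ need not extend to $Q$, and the next lemma is our substitute for an extension.

\begin{lem}\label{lem:approx}
There are a colimit-preserving functor $U\colon\Loc(Q^\circ)\to\Loc(Q)$ and a natural resolving morphism $\eta_E\colon E\to j^*U(E)$, with a natural null-homotopy over $\partial D$. The fibre $W(E)$ of $\eta_E$ admits a natural equivalence
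\[
\sigma_E\colon A\otimes E_q\longrightarrow W(E)_q,
\]
which is $B$-linear on cohomology, with $B$ acting on the factor $A$ alone.
\end{lem}

\begin{proof}
Put $U(E)=j_\sharp\Cone(i_\sharp i^*E\to E)$. Let $\eta_E$ be the map from $E$ to the cone, followed by the unit of the adjunction. Its composite with $i_\sharp i^*E\to E$ is canonically null. This gives the null-homotopy over $\partial D$, and also a map
\begin{equation}\label{eq:free}
q_\sharp E_q\to i_\sharp i^*E\to W(E)
\end{equation}
lifting the counit $q_\sharp E_q\to E$. The counit is onto on cohomology, so $H(\eta_E)=0$.

Since $A$ is free over $B$, the surjection $R\to A$ has a $B$-linear section. Lift it to a linear map from $A$ to the cycles in $C_*(\Omega Q^\circ)$. The stalk of $q_\sharp E_q$ is $C_*(\Omega Q^\circ)\otimes E_q$, so composing with \eqref{eq:free} defines $\sigma_E$. It is natural, and $B$-linear on cohomology. We must show that it is an equivalence.

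Suppose first that $E=j^*E'$, and let $d\colon D\to Q$ be the inclusion. By excision, $U(E)=\Cone(d_\sharp d^*E'\to E')$. Hence $W(E)=j^*d_\sharp d^*E'$, and \eqref{eq:free} induces the natural map $R\otimes H(E)\to A\otimes H(E)$. So $\sigma_E$ is an equivalence in this case.

In general, $E\mapsto\Cone(\sigma_E)$ is $k$-linear and preserves colimits. It is therefore given by tensoring with a right $C_*(\Omega Q^\circ)$-module $C$. This module is the value of the functor on $q_\sharp k$, so its cohomology is bounded above. The ordinary local system $k[\pi_1Q^\circ]$ extends to $Q$, since $n\geq3$. Thus $C\otimes_{C_*(\Omega Q^\circ)}k[\pi_1Q^\circ]=0$. The highest non-zero cohomology group of $C$ would survive in this tensor product, so $C=0$.
\end{proof}

In particular, $\eta_k$ is the restriction of a morphism
\[
\alpha\colon k\longrightarrow V=\Cone(d_\sharp k\to k)
\]
on $Q$, which has a null-homotopy over $D$. This is a derived form of the Berstein--Schwarz class.

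Let $z\colon k\to E$ be a morphism of any degree with $H(z)=0$. The cohomology of its cone is an extension of $B$-modules. We write $e(z)\in\Ext^1_B(k,H(E))$ for its class, which is natural in $E$.

\begin{lem}\label{lem:detect}
Let $\eta\colon E\to E'$ be resolving, let $C\in\Loc(Q^\circ)$, and let $z\colon k\to C\otimes E$.
\begin{enumerate}
\item If $H(z)\neq0$, then $e((1\otimes\eta)z)\neq0$.
\item If $H(z)=0$ and $e(z)\neq0$, then $(1\otimes\eta)z\neq0$.
\end{enumerate}
The same holds for $\bK$-linear local systems and tensor products over $\bK$, when $\eta=\eta_E$.
\end{lem}

\begin{proof}
Let $W$ be the fibre of $\eta$. We have an exact sequence of $B$-modules
\[
0\to H(C\otimes E')[-1]\to H(C\otimes W)\to H(C\otimes E)\to0
\]
whose middle term is free. In the $\bK$-linear case that term is $A\otimes(H(C)\otimes_\bK H(E))$, which is again free. So $\Ext_B^0(k,-)$ and $\Ext_B^1(k,-)$ vanish on it.

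In (1), the class in question is the image of $H(z)$ under the connecting map, which is injective. In (2), if the composite vanished then $z$ would lift to $\tilde z\colon k\to C\otimes W$. We would have $H(\tilde z)=0$ and $e(\tilde z)=0$, and hence $e(z)=0$.
\end{proof}

\subsection{Commutativity and the rank of the microstalk}

Let $Q$ be a deep summand of $Q_v$, with $Q^\circ\subset Q_v^\circ$. Choose a map $\fc\to Q$ which is the identity on $Q^\circ$ and sends the rest of $\fc$ into $D$. Through this map, $\Loc(Q)$ acts on $\cC$ and on $\Loc^\tau(L)$. Write
\[
\bE\colon\Loc^\tau(L)\longrightarrow\Loc(Q^\circ)
\]
for $\Phi$ followed by restriction. By the sheaf property, $\cC=\Loc(Q^\circ)\times_{\Loc(\partial D)}\cC'$, where $\cC'$ is the category of microsheaves on the rest of $\fc$. This is compatible with the action of $\Loc(Q)=\Loc(Q^\circ)\times_{\Loc(\partial D)}\Loc(D)$.

Consequently, a morphism $\phi\colon\bE T\to\bE T'$ with a null-homotopy over $\partial D$ extends by zero to a morphism in $\cC$. As $\Phi$ is fully faithful, this defines
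\[
\phi^\natural\colon T\to T',\qquad \bE(\phi^\natural)=\phi.
\]
The construction is natural, and is compatible with composition on either side with morphisms of $\Loc^\tau(L)$. Moreover, if $u$ is a morphism in $\Loc(Q)$ with a null-homotopy over $D$, then
\begin{equation}\label{eq:byzero}
1_T\otimes u=(1_{\bE T}\otimes j^*u)^\natural .
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:rank}]
All tensor products and duals are over $\bK$. By Proposition \ref{prop:embedding}(2), $E=\bE\cL$ has finite rank. Let $C=E\otimes E^\vee$ be its local system of endomorphisms, let $\theta\colon E\to E\otimes C^\vee$ be adjoint to the action of $C$, and put $U=U(C^\vee)$ and $\eta=\eta_{C^\vee}$. The morphism
\[
c=(1\otimes\eta)\theta\colon E\longrightarrow E\otimes U=\bE(\cL\otimes U)
\]
has a null-homotopy over $\partial D$, so it lifts to $c^\natural\colon\cL\to\cL\otimes U$.

Since $\cL$ has rank one, $c^\natural=1\otimes u$ for some morphism $u\colon\bK\to U$ on $L$. So $(c^\natural\otimes1)c^\natural=1\otimes u\otimes u$ is invariant under exchanging the two copies of $U$. Applying $\bE$, the same is true of $(c\otimes1)c$.

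Let $z\colon k\to C\otimes C^\vee\otimes C^\vee$ be adjoint to the commutator bracket of $C$. Up to sign, it is the difference between $(\theta\otimes1)\theta$ and its composite with the exchange of the two copies of $C^\vee$. We have therefore shown that
\[
(1\otimes\eta\otimes\eta)z=0.
\]
If $H(z)$ were non-zero, this would contradict Lemma \ref{lem:detect}, with part (1) applied to one copy of $\eta$ and part (2) to the other. So the algebra $\End_\bK(H(E))$ is graded commutative, and $H(E)$ has rank at most one.
\end{proof}

\subsection{Local systems of higher rank}\label{sec:higher}

Assume the hypotheses of Proposition \ref{prop:pure}, so that $\bE$ is defined on $\Loc(L)$. By Proposition \ref{prop:rank}, $\bE k$ is zero or has rank one. In the second case we tensor $\bE$ with the inverse of $\bE k$, so that $\bE k=k$. This preserves the properties listed in the previous subsection.

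\begin{lem}\label{lem:ghost}
Suppose $\bE k=k$. For $T,T'\in\Loc(L)$, the morphism
\[
h=\bE\big(\eta_{\bE T}^\natural\otimes1_{T'}\big)\colon\ \bE(T\otimes T')\longrightarrow U(\bE T)\otimes\bE T'
\]
satisfies $H(h)=0$.
\end{lem}

\begin{proof}
Compose the stalk of $h$ with the connecting map $U(\bE T)\to W(\bE T)[1]$, which is injective on cohomology. By Lemma \ref{lem:approx}, we get a natural transformation
\[
\bE(T\otimes T')_q\longrightarrow A\otimes(\bE T)_q\otimes(\bE T')_q[1].
\]
Both sides are $k$-linear and preserve colimits in each variable, so they are given by kernels in $\Loc(L\times L)$. By Proposition \ref{prop:embedding}(2), the kernel of $T\mapsto(\bE T)_q$ is compact. The kernel of the left side is its image under $\Delta_\sharp$, where $\Delta$ is the diagonal, and so is compact too. Hence the transformation factors through a finite-dimensional subspace $A_0\subset A$.

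Thus the image of $H(h)$ is identified with a $B$-submodule $I\subset A\otimes X$ contained in $A_0\otimes X$. Here $X=H(\bE T)\otimes H(\bE T')[1]$, with $B$ acting on its second factor. The image of the contraction $I\otimes X^\vee\to A$ is a finite-dimensional submodule $A_1\subset A$. The inclusion of $A_1$ is an invariant element of the free module $A\otimes A_1^\vee$, so it vanishes. Hence $A_1=0$ and $I=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:pure}]
We may assume that $\bE T\neq0$ for some ordinary $T$. Since $\cV F_v$ is compact, the degrees of $H(\bE T)$ are bounded uniformly over all ordinary $T$. Let $m$ be the least degree which occurs, say for $T_1$. The cohomology $C$ of $\bE T_1$ in degree $m$ is an ordinary local system, so it extends to $Q$. Put $T=\sHom(C,T_1)$, which is ordinary, and $E=\bE T$. By Proposition \ref{prop:embedding}(1), $E=\sHom(C,\bE T_1)$. The truncation map $C[-m]\to\bE T_1$ therefore gives
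\[
\iota\colon k[-m]\to E,\qquad H(\iota)\neq0.
\]

If $\bE k=0$, then \eqref{eq:byzero} shows that $\alpha$ pulls back to zero on $L$. Hence $1_E\otimes\alpha=\bE(1_T\otimes\alpha)=0$, so $\iota\otimes\alpha=0$. This contradicts Lemma \ref{lem:detect}(1), and proves the first assertion.

Now let $\bE k=k$. We show that $m\geq0$. Put $U=U(E)$. On $L$, consider the composite
\[
k[-m]\xrightarrow{\ (\iota\otimes\alpha)^\natural\ }T\otimes V\xrightarrow{\ \eta_E^\natural\otimes1\ }U\otimes V.
\]
It equals $(\eta_E\iota\otimes\alpha)^\natural$. The morphism $\eta_E\iota\otimes\alpha$ also extends by zero to a morphism $u$ on $Q$, and by \eqref{eq:byzero} our composite is the pullback of $u$. Tensor the composite with $T$ and apply $\bE$. We find that $j^*u\otimes1_E$ factors through $h\otimes1_V$, where $h\colon\bE(T\otimes T)\to U\otimes E$ is the morphism of Lemma \ref{lem:ghost}. Precomposing with $\iota$, we see that $z\otimes\alpha$ factors through $h\otimes1_V$, where
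\[
z=\eta_E\iota\otimes\iota\colon k[-2m]\to U\otimes E.
\]

Let $p\colon U\otimes E\to\Cone(h)$ be the natural map. Then $pz\otimes\alpha=0$, so $e(pz)=0$ by Lemma \ref{lem:detect}(2). On the other hand, $e(z)\neq0$ by Lemma \ref{lem:detect}(1). Lemma \ref{lem:ghost} gives an exact sequence of $B$-modules
\[
0\to H(U\otimes E)\xrightarrow{\ p\ }H(\Cone h)\to H(\bE(T\otimes T))[1]\to0.
\]
It follows that $e(z)$ is the image, under the connecting map, of a non-zero invariant element of $H(\bE(T\otimes T))$ in degree $2m$. Since $T\otimes T$ is ordinary, the minimality of $m$ gives $2m\geq m$. Thus $\bE T'$ lies in non-negative degrees for every ordinary $T'$.

For the opposite bound, reverse the sign of the Liouville form. This gives a plumbing of the same manifolds, and replaces $\cW(M)$, $\cW(T^*L)$ and $\cV$ by their opposites. Linear duality takes modules over a category to modules over its opposite. It commutes with pullback, takes rank one objects to rank one objects, and takes ordinary local systems to ordinary local systems. By Proposition \ref{prop:embedding}(2), the bound just proved then says that the dual of $(\bE T')_q$ lies in non-negative degrees. Hence $\bE T'$ lies in degree $0$.
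\end{proof}

\end{document}
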